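# The classification of Hermitian manifolds with parallel Bismut torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify Hermitian manifolds whose Bismut connection has parallel torsion, in every dimension and with no assumption on holonomy or curvature. Locally they are abelian principal bundles over products of three kinds of factors: Kähler manifolds, twistor spaces of positive quaternionic Kähler manifolds, and explicit homogeneous spaces built from parabolic subalgebras. We also classify the complete simply connected ones.

## 1. Introduction

The Bismut connection $\nabla$ of a connected Hermitian manifold $(M,g,J)$ is the unique Hermitian connection whose torsion $T$ is a 3-form. The manifold is **BTP** if $\nabla T=0$. It is **BAS** (Bismut–Ambrose–Singer) if the curvature $R$ of $\nabla$ is parallel as well.

### Previous results

Alexandrov [A] proved that non-Kähler BTP manifolds with holonomy $Sp(n)U(1)$ are twistor spaces. Other classifications also require a restriction on the dimension or an additional hypothesis.

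- Complex dimension three was studied by Alexandrov–Friedrich–Schoemann [AFS], Schoemann [S] and Zhao–Zheng [ZZ1, ZZ2].
- Barbaro–Pediconi–Tardini [BPT] classified the pluriclosed case, and Podestà–Zheng [PZ] the compact Chern-flat case.
- Barbaro–Pediconi [BP] proved a reduction theorem for BAS manifolds. They classified the simply connected ones in the compact, noncompact semisimple and nilpotent cases.
- Ni [Ni] determined the complex irreducible holonomy representations.

General submersion theorems for parallel skew torsion are in [CMS, MS]. In 2026, Wang and Zheng [WZ] described the classification of balanced BTP manifolds as "still wide open in dimensions 4 or higher".

We solve the general problem. The result is the Hermitian counterpart of Nagy's structure theorem for nearly Kähler manifolds [Na].

### The basic factors

Each basic factor $N$ comes with a space $\mathfrak z(N)$ of parallel $(1,1)$-forms. Viewed as skew endomorphisms, these forms commute and annihilate the torsion.

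**(K) Kähler manifolds**, with $\mathfrak z(N)=\mathbb R\omega$.

**(T) Twistor spaces** of quaternionic Kähler manifolds of positive scalar curvature, not necessarily complete. In real dimension four the base is self-dual Einstein. We use the integrable complex structure and Alexandrov's metric $g_{\mathcal H}+g_{\mathcal V}$. Here $\mathcal H,\mathcal V$ are the horizontal and vertical distributions, and $g_{\mathcal H}+2g_{\mathcal V}$ is the Kähler–Einstein metric. Put $\mathfrak z(N)=\mathbb R(\omega_{\mathcal H}+2\omega_{\mathcal V})$.

**(P) Parabolic spaces.** Choose:

- a compact simple Lie algebra $\mathfrak u$ with an invariant inner product $Q_0$;
- a decomposition $\mathfrak u^{\mathbb C}=\mathfrak n\oplus\mathfrak l^{\mathbb C}\oplus\bar{\mathfrak n}$, where $\mathfrak l\subset\mathfrak u$ and $\mathfrak l^{\mathbb C}\oplus\mathfrak n$ is parabolic with nilradical $\mathfrak n$;
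- a splitting $\mathfrak l=\mathfrak l_0\oplus\mathfrak k$ into ideals, with $\mathfrak k$ semisimple.

Either $\mathfrak n$ or $\mathfrak k$ may be zero, but we require $\mathfrak k^{\mathbb C}\ltimes\mathfrak n$ to be nonabelian. Let $\mathfrak g=\mathfrak u\oplus\mathfrak k^{\mathbb C}$, a direct sum of real Lie algebras. Then $\mathfrak g^{\mathbb C}=\mathfrak u^{\mathbb C}\oplus\mathfrak k^{\mathbb C}\oplus\mathfrak k^{\mathbb C}$, with conjugation $(x,y,z)\mapsto(\bar x,\bar z,\bar y)$. Set

$$
\begin{gathered}
Q=Q_0\oplus(-Q_0)\oplus(-Q_0),\qquad
\mathfrak h=\mathfrak l_0\oplus\{(x,x,x):x\in\mathfrak k\},\\
\mathfrak m^+=\mathfrak n\oplus\{(x,x,0):x\in\mathfrak k^{\mathbb C}\}.
\end{gathered}\tag{1}
$$

The subalgebra $\mathfrak m^+$ is isotropic, $\mathfrak h$-invariant and orthogonal to $\mathfrak h$. Also $Q(v,\bar v)>0$ for $0\ne v\in\mathfrak m^+$. By dimension, $\mathfrak m=\mathfrak h^\perp$ is therefore a Hermitian vector space with $(1,0)$-part $\mathfrak m^+$.

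Let $G$ be the simply connected group of $\mathfrak g$, and $G_o$ the connected subgroup of $\mathfrak h$, which is compact. The parabolic space is the Hermitian manifold $X=G/G_o$. It is naturally reductive, so its canonical connection is its Bismut connection and $X$ is BAS. Let $\mathfrak z(X)$ be the centre $\mathfrak z(\mathfrak h)\subset\mathfrak u(\mathfrak m)$, viewed as a space of invariant 2-forms.

For $\mathfrak k=0$ we obtain flag manifolds with normal metrics, and for $\mathfrak n=0$ complex simple groups. In general, $X$ fibres over a flag manifold with a complex semisimple group as fibre. I have not found these mixed examples in the literature. The smallest is a fivefold over $\mathbb{CP}^2$.

### Main results

Let $N=N_1\times\dots\times N_r$ be a product of basic factors. Let $E$ be a Hermitian vector space, possibly zero, viewed as an abelian group. On a principal $E$-bundle over $N$ with connection form $\theta$, consider the conditions

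$$
d\theta\in\Big(\bigoplus_j\mathfrak z(N_j)\Big)\otimes E,\qquad g=g_N+|\theta|^2,\qquad J=J_N\oplus J_E. \tag{2}
$$

**Theorem A.** *A Hermitian manifold is BTP if and only if it is locally holomorphically isometric to a bundle of the form (2).*

The orbits of $E$ need not be closed, so the global statement takes a different form. A **block** is one of the complete simply connected manifolds $P$ listed below. It carries a locally free action of a vector group $\mathfrak a$, an $\mathfrak a$-valued connection form $\eta$, and an invariant Hermitian structure on $\ker\eta$. Its local quotients by $\mathfrak a$ are basic factors.

1. A Kähler manifold or a twistor space as in (T), with $\mathfrak a=0$.
2. A Sasakian manifold, with its Reeb flow, contact form and transverse Kähler structure.
3. A 3-Sasakian manifold of dimension at least 7, with one of its Reeb flows and the corresponding contact form. The transverse metric is halved on the plane of the other two Reeb fields, then multiplied by any positive constant.
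4. The bundle $\widehat X=G/[G_o,G_o]$ over a parabolic space. Here $\mathfrak a=\mathfrak z(\mathfrak h)$ acts on the right, and $\eta$ is the $\mathfrak z(\mathfrak h)$-component of the Maurer–Cartan form.

Let $(P,\mathfrak a,\eta)$ be a product of blocks and $\lambda:\mathfrak a\to E$ a real linear map. Let $\mathfrak a$ act on $P\times E$ by $s(p,e)=(sp,e-\lambda s)$. Call $\lambda$ **regular** if this action, modulo its kernel, is free and proper. For example, injective maps are regular. The quotient $P\times_\lambda E$ then has the structure (2), with $\theta=de+\lambda\eta$.

**Theorem B.** *The complete simply connected BTP manifolds are exactly the manifolds $P\times_\lambda E$ with $\lambda$ regular.*

The Kähler, quaternionic Kähler, Sasakian and 3-Sasakian manifolds in these theorems are arbitrary. Section 8 deduces a de Rham theorem, the full BAS classification, the balanced classification, and a rigidity theorem for compact manifolds of Kähler type.

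### Method

After removing an abelian part, we average the curvature to obtain a Lie algebra with an invariant quadratic form. This follows Cleyton–Swann [CS] and the constructions of Nomizu and Kostant [No, K]. The complex structure gives a coisotropic subalgebra, which we determine using positivity of the metric.

Steps 1 and 3 of Section 4 adapt ideas from the classification of Lagrangian subalgebras [D]. The abelian reduction has precedents in [ZZ1, BP].

## 2. Preliminaries

We identify a skew endomorphism $A$ with $\langle A\cdot,\cdot\rangle$, and write $T(X,Y,Z)=\langle T(X,Y),Z\rangle$ and $T_X=T(X,\cdot)$. For a complex subspace $F$ of a Hermitian space $\mathfrak m$, its $(1,0)$-part is $F^+$.

Given a Hermitian connection with skew torsion, $J$ is integrable exactly when $T$ has type $(2,1)+(1,2)$. Equivalently, $T(\mathfrak m^+,\mathfrak m^+)\subset\mathfrak m^+$. All torsion forms below have this type. Put
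$$\mathfrak{st}(T)=\{A\in\mathfrak u(\mathfrak m):A\cdot T=0\}.$$

A **curvature for $T$** is a symmetric map $R:\Lambda^2\mathfrak m\to\mathfrak{st}(T)\subset\Lambda^2\mathfrak m$ such that
$$\mathfrak S\,R(X,Y)Z=\mathfrak S\,T(T(X,Y),Z),\tag{3}$$
where $\mathfrak S$ is the cyclic sum. The Bismut curvature of a BTP manifold has these properties [A, §3]. Two curvatures for $T$ with values in $\mathfrak h$ differ by an element of $\mathcal K(\mathfrak h)$, the space of Riemannian algebraic curvature tensors with values in $\mathfrak h$.

Suppose that $\mathfrak h=\operatorname{im}R$ annihilates $R$. By [No, K], $\mathfrak g=\mathfrak h\oplus\mathfrak m$ is a Lie algebra, with $\mathfrak h$ a subalgebra and
$$[A,X]=AX,\qquad [X,Y]=-R(X,Y)-T(X,Y).$$
It has a nondegenerate invariant symmetric form $Q$, defined by
$$Q|_{\mathfrak m}=\langle\,,\rangle,\qquad Q(\mathfrak h,\mathfrak m)=0,\qquad Q(A,R(X,Y))=-\langle AX,Y\rangle.$$
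We call $(\mathfrak g,\mathfrak h,Q,\mathfrak m^+)$ the **model** of $(T,R)$.

We use the following known results.

**(F1)** [A, Proposition 5.1, Theorems 6.1 and 7.1]. Say that $T$ has *twistor type* if $\mathfrak m=\mathcal H\oplus\mathcal V$ orthogonally, $\dim_{\mathbb C}\mathcal V=1$, and
$$T=\beta\wedge\bar\alpha+\bar\beta\wedge\alpha.$$
Here $\beta$ is a nondegenerate $(2,0)$-form on $\mathcal H\neq0$, and $\alpha$ is a nonzero $(1,0)$-form on $\mathcal V$. The spaces (T) are BTP, with torsion of twistor type and $\mathcal H,\mathcal V$ parallel. Conversely, a Hermitian manifold with these properties is locally a space (T), and globally so if it is complete.

**(F2)** [P]. If $J$ is a left-invariant complex structure on a compact Lie group, then some maximal abelian subalgebra of its Lie algebra is $J$-invariant.

**(F3)** (Malcev, Mostow [M]). A completely reducible Lie algebra of derivations preserves some Levi factor. In a perfect complex Lie algebra with trivial centre and radical $\mathfrak r$, the elements of $\mathfrak r$ are ad-nilpotent. In such an algebra, every subalgebra acting completely reducibly lies in a Levi factor, and any two Levi factors are conjugate by some $e^{\operatorname{ad}x}$ with $x\in\mathfrak r$.

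**(F4)** (Morozov, Borel–Tits [BT]). If a subalgebra of a complex reductive Lie algebra lies in no proper parabolic subalgebra, then its radical is central in the ambient algebra.

**(F5)** [KN, VI.7]. For connections with parallel torsion and curvature, a linear isomorphism of tangent spaces matching these tensors extends to a local affine isomorphism. The extension is global if both manifolds are complete and simply connected.

## 3. The abelian part of the torsion

Define the complex, $\mathfrak{st}(T)$-invariant subspaces
$$\mathcal A(T)=\{\xi:T_\xi,T_{J\xi}\in\mathfrak{st}(T)\},\qquad E(T)=\{\xi\in\mathcal A(T):\mathfrak{st}(T)\xi=0\}.$$
Call $T$ **reduced** if $\mathcal A(T)=0$. In that case $\ker T$ contains no nonzero complex subspace.

**Lemma 1.** *Let $\xi_a$ be a real orthonormal basis of $E=E(T)$, with dual forms $\theta_a$, and put $F_a=T_{\xi_a}$. The $F_a$ are central in $\mathfrak{st}(T)$ and vanish on $E$. There is an $\mathfrak{st}(T)$-invariant orthogonal complex splitting $\mathfrak m=E\oplus W\oplus\mathfrak m'$ such that*
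$$T=T'+\sum_a\theta_a\wedge F_a,$$
*where $T'\in\Lambda^3\mathfrak m'$ is reduced.*

*Proof.* Write $\mathcal A=\mathcal A(T)$. Invariance of $\mathcal A$ gives $T(\mathcal A,\mathcal A)\subset\mathcal A$. Every contraction of $T|_{\mathcal A}$ has type $(1,1)$, which forces $T|_{\mathcal A}=0$. Hence $T(\mathcal A,\mathcal A)=0$.

For $A\in\mathfrak{st}(T)$ we have $[A,T_\xi]=T_{A\xi}$. So $\{T_\xi:\xi\in\mathcal A\}$ is an abelian ideal of the compact algebra $\mathfrak{st}(T)$, and is therefore central. The same identity now gives
$$\mathcal A=E\oplus\mathfrak{st}(T)\mathcal A,\qquad \mathfrak{st}(T)\mathcal A\subset\ker T.\tag{4}$$

Let $S=T|_{E^\perp}$. Then $T=S+\sum\theta_a\wedge F_a$, and $\mathfrak{st}(T)\subset\mathfrak{st}(S)$.

We claim that $E(S)=0$. If $\xi\in E(S)$, then $\xi$ is killed by $\mathfrak{st}(T)$, and in particular by every $F_a$. Thus $T_\xi=S_\xi$. This element is central in $\mathfrak{st}(S)$, so it commutes with the $F_a$ and annihilates $T$. The same holds for $J\xi$. Hence $\xi\in E\cap E^\perp=0$.

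By (4) applied to $S$, the space $W=\mathcal A(S)$ lies in $\ker S$. Let $\mathfrak m'$ be its orthogonal complement in $E^\perp$, and $T'=S|_{\mathfrak m'}$. Then $\mathcal A(T')\subset\mathcal A(S)\cap\mathfrak m'=0$. ∎

**Lemma 2.** *If $T$ is reduced and $R$ is a curvature for $T$, then no nonzero vector is annihilated by $\operatorname{im}R$.*

*Proof.* The common kernel $F$ of $\operatorname{im}R$ is complex, and $T(F,F)\subset F$. For $\xi\in F$, symmetry gives $R(\xi,\cdot)=0$. Then (3) says that $T_\xi\cdot T=0$. Thus $(F,T)$ is a Lie algebra with an invariant inner product, $\xi\mapsto T_\xi$ is a representation on $\mathfrak m$, and $F^+$ is a subalgebra.

If $F\ne0$, then (F2) gives $0\neq\xi\in F$ with $T(\xi,J\xi)=0$. The skew operators $T_\xi$ and $T_{J\xi}$ commute, so $T_\xi-iT_{J\xi}$ is normal. It preserves $\mathfrak m^+$, because $\xi-iJ\xi\in\mathfrak m^+$. By normality its adjoint also preserves $\mathfrak m^+$. Hence $T_\xi$ and $T_{J\xi}$ commute with $J$. This gives $\xi\in\mathcal A(T)$, a contradiction. ∎

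## 4. Models with reduced torsion

**Theorem 3.** *Every model with reduced torsion is an orthogonal direct sum of parabolic models (1).*

*Proof.* The algebra $\mathfrak h\subset\mathfrak u(\mathfrak m)$ preserves an inner product on $\mathfrak g$, so it acts completely reducibly. By Lemma 2, its fixed vectors in $\mathfrak g$ are exactly $\mathfrak z(\mathfrak h)$. Since $\mathfrak h$ acts faithfully on $\mathfrak m$, the centre of $\mathfrak g$ is zero. As $[\mathfrak g,\mathfrak g]^\perp$ is the centre, $\mathfrak g$ is perfect.

Let $\mathfrak r$ be the radical of $\mathfrak g^{\mathbb C}$. Its elements are ad-nilpotent, while those of $\mathfrak z(\mathfrak h)^{\mathbb C}$ are ad-semisimple. So $\mathfrak h$ fixes no nonzero vector of $\mathfrak r$.

The subalgebra $\mathfrak q=\mathfrak h^{\mathbb C}\oplus\mathfrak m^+$ satisfies $\mathfrak q^\perp=\mathfrak m^+$. By invariance of $Q$, the space $\mathfrak m^+$ is an ideal of $\mathfrak q$.

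**Step 1: a triangular decomposition.** Among the preimages in $\mathfrak g^{\mathbb C}$ of parabolic subalgebras of $\mathfrak g^{\mathbb C}/\mathfrak r$, choose a minimal one $\mathfrak p$ containing $\mathfrak q$. Put $\mathfrak n=\mathfrak p^\perp$. Then $\mathfrak n\subset\mathfrak m^+$, and $\mathfrak n$ is an ideal of $\mathfrak p$.

By positivity, $\mathfrak n\oplus\bar{\mathfrak n}$ is nondegenerate. Its orthogonal complement is the subalgebra $\mathfrak d=\mathfrak p\cap\bar{\mathfrak p}$, which contains $\mathfrak r$. With $\mathfrak v=\mathfrak m^+\cap\mathfrak d$, we get
$$
\mathfrak g^{\mathbb C}=\mathfrak n\oplus\mathfrak d\oplus\bar{\mathfrak n},\quad
\mathfrak p=\mathfrak n\oplus\mathfrak d,\quad
\mathfrak m^+=\mathfrak n\oplus\mathfrak v,\quad
\mathfrak d=\mathfrak h^{\mathbb C}\oplus\mathfrak v\oplus\bar{\mathfrak v}.\tag{5}
$$

Any two parabolic subalgebras share a Cartan subalgebra, so $\mathfrak d/\mathfrak r$ contains a Cartan subalgebra of $\mathfrak g^{\mathbb C}/\mathfrak r$. The space $\mathfrak n$ embeds in $\mathfrak p/\mathfrak r$ as an ideal meeting this Cartan subalgebra trivially. It is therefore a sum of root spaces in the nilradical. Since $\dim\mathfrak n=\operatorname{codim}\mathfrak p$, it is the whole nilradical. Thus $\mathfrak d/\mathfrak r$ is a reductive Levi subalgebra of $\mathfrak p/\mathfrak r$.

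By minimality of $\mathfrak p$, the image of $\mathfrak h^{\mathbb C}\oplus\mathfrak v$ lies in no proper parabolic subalgebra of $\mathfrak d/\mathfrak r$. The radical $\mathfrak w$ of $\mathfrak v$ is a solvable ideal of $\mathfrak h^{\mathbb C}\oplus\mathfrak v$. By (F4), its image in $\mathfrak d/\mathfrak r$ is central. Since $\mathfrak h$ has no fixed vectors in $\mathfrak m^+$, it follows that
$$\mathfrak w=[\mathfrak h,\mathfrak w]\subset\mathfrak r.$$

**Step 2: $\mathfrak g$ is semisimple.** Choose an $\mathfrak h$-invariant Levi decomposition $\mathfrak v=\mathfrak s\ltimes\mathfrak w$. An element of $\mathfrak z(\mathfrak h)$ acts on $\mathfrak s$ as $\operatorname{ad}y$ for an $\mathfrak h$-fixed $y\in\mathfrak s$, so it acts trivially. Hence $\mathfrak h^{\mathbb C}\oplus\mathfrak s$ is reductive with centre $\mathfrak z(\mathfrak h)^{\mathbb C}$, and acts completely reducibly on $\mathfrak g^{\mathbb C}$. By (F3) it lies in a Levi factor $\mathfrak g_0$.

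Only one Levi factor contains $\mathfrak h^{\mathbb C}$. Indeed, suppose $e^{\operatorname{ad}x}\mathfrak g_0$ contains it, with $x\in\mathfrak r$. For $A\in\mathfrak h$,
$$e^{-\operatorname{ad}x}A-A\in\mathfrak g_0\cap\mathfrak r=0.$$
Since $\operatorname{ad}x$ is nilpotent, $[x,A]=0$. Therefore $x=0$.

It follows that $\bar{\mathfrak g}_0=\mathfrak g_0$, so $\mathfrak h^{\mathbb C}\oplus\mathfrak s\oplus\bar{\mathfrak s}\subset\mathfrak g_0$. The last equation of (5) now gives $\mathfrak r=\mathfrak w\oplus\bar{\mathfrak w}$. By positivity this ideal is nondegenerate, so it is a direct summand of the perfect algebra $\mathfrak g^{\mathbb C}$. Being solvable, it vanishes.

Thus $\mathfrak g$ is semisimple, $\mathfrak d$ is reductive, and $\mathfrak v=\mathfrak s$.

**Step 3: each simple ideal of $\mathfrak s$ is a diagonal.** The orthogonal space of $\mathfrak s$ in $\mathfrak d$ is $\mathfrak h^{\mathbb C}\oplus\mathfrak s$. This algebra is the sum of its ideal $\mathfrak s$ and an ideal commuting with $\mathfrak s$. The quotient of $\mathfrak d$ by it is $\mathfrak s^*$ as an $\mathfrak s$-module. So for each simple ideal $\mathfrak s_\alpha$ of $\mathfrak s$, the $\mathfrak s_\alpha$-module $\mathfrak d$ consists of two adjoint modules and a trivial module.

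On each simple ideal of $\mathfrak d$, the form $Q$ is a nonzero multiple of the Killing form. Hence the isotropic simple algebra $\mathfrak s_\alpha$ cannot lie in a single one. It therefore projects nontrivially to exactly two, say $\mathfrak d_1$ and $\mathfrak d_2$.

Each of these is the sum of the image of $\mathfrak s_\alpha$ and its centralizer. The image is thus an ideal, so both projections are isomorphisms. Different $\mathfrak s_\alpha$ commute, so they give disjoint pairs $\{\mathfrak d_1,\mathfrak d_2\}$.

**Step 4: the real structure.** No nonzero sum of simple ideals of $\mathfrak d$ lies in $\mathfrak m^{\mathbb C}$. Such a sum would be orthogonal to $\mathfrak h$, hence would commute with $\mathfrak h$, contrary to Lemma 2.

Since $Q(\mathfrak s_\alpha,\bar{\mathfrak s}_\alpha)\neq0$, the pair $\{\mathfrak d_1,\mathfrak d_2\}$ meets its conjugate pair. It cannot equal its conjugate pair, for then $\mathfrak d_1\oplus\mathfrak d_2=\mathfrak s_\alpha\oplus\bar{\mathfrak s}_\alpha\subset\mathfrak m^{\mathbb C}$. After reordering, $\bar{\mathfrak d}_1=\mathfrak d_1$, and $\mathfrak d_3=\bar{\mathfrak d}_2$ is a third ideal.

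Suppose $\mathfrak d_3$ belonged to the pair of another $\mathfrak s_\beta$. Its partner $\mathfrak d_4$ would be self-conjugate, and
$$\mathfrak d_1\oplus\mathfrak d_2\oplus\mathfrak d_3\oplus\mathfrak d_4=\mathfrak s_\alpha\oplus\bar{\mathfrak s}_\alpha\oplus\mathfrak s_\beta\oplus\bar{\mathfrak s}_\beta\subset\mathfrak m^{\mathbb C}.$$
This is again impossible. So the triples $\{\mathfrak d_1,\mathfrak d_2,\mathfrak d_3\}$ for different $\alpha$ are disjoint.

Identify the members of a triple so that $\mathfrak s_\alpha=\{(x,x,0)\}$ and $\bar{\mathfrak s}_\alpha=\{(x,0,x)\}$. Conjugation becomes $(x,y,z)\mapsto(\bar x,\bar z,\bar y)$. Isotropy gives $Q=Q_1\oplus(-Q_1)\oplus(-Q_1)$ on the triple. Positivity says that $Q_1$ is positive definite on $\mathfrak k_\alpha=\mathfrak d_1\cap\mathfrak g$.

By (5), $\mathfrak h^{\mathbb C}$ is the orthogonal complement of $\mathfrak s\oplus\bar{\mathfrak s}$ in $\mathfrak d$. It is therefore the sum of the diagonals $\{(x,x,x)\}$ and of the ideal $\mathfrak l_0^{\mathbb C}$ complementary to all the triples.

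The real algebra $(\mathfrak d_2\oplus\mathfrak d_3)\cap\mathfrak g\cong\mathfrak k_\alpha^{\mathbb C}$ is simple and noncompact. It acts orthogonally on the Euclidean space $\mathfrak e=(\mathfrak n\oplus\bar{\mathfrak n})\cap\mathfrak g$, hence trivially. It is therefore an ideal of $\mathfrak g$. With $\mathfrak k=\bigoplus\mathfrak k_\alpha$ and $\mathfrak l=\mathfrak l_0\oplus\mathfrak k$, we obtain a splitting into ideals
$$\mathfrak g=\mathfrak u\oplus\mathfrak k^{\mathbb C},\qquad\text{where }\ \mathfrak u=\mathfrak l\oplus\mathfrak e.$$
All the formulas (1) hold with $Q_0=Q|_{\mathfrak u}$.

**Step 5: $\mathfrak u$ is compact.** Parabolic subalgebras split along simple ideals, and each $\mathfrak k_\alpha$ lies in one simple ideal of $\mathfrak u$. So the model splits, and we may assume that $\mathfrak u$ is simple.

If $\mathfrak n=0$, then $\mathfrak u=\mathfrak k$, because $\mathfrak h$ contains no nonzero ideal of $\mathfrak g$. In this case we are done.

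Let $\mathfrak n\ne0$. If $\mathfrak u^{\mathbb C}$ were a sum of two conjugate simple ideals, then $\mathfrak n$ would meet one of them in a vector $x\ne0$ with $Q(x,\bar x)=0$. So $\mathfrak u^{\mathbb C}$ is simple, and $Q_0=cB$, where $B$ is the Killing form and $c\ne0$ is real. The algebra $\mathfrak l$ is the projection of $\mathfrak h$ to $\mathfrak u$. It is thus compactly embedded, and $B$ is negative definite on it.

If $c>0$, then $Q_0$ is negative on $\mathfrak l$, so $\mathfrak k=0$. Also $B$ is positive on $\mathfrak e$, so $\mathfrak l\oplus\mathfrak e$ is a Cartan decomposition. Then $T$ vanishes on this summand, contradicting reducedness.

Hence $c<0$, the algebra $\mathfrak u$ is compact, and $Q_0$ is positive definite. Finally, $\mathfrak m^+$ is nonabelian because $T\neq0$ on the summand. ∎

## 5. How far the torsion determines the curvature

**Proposition 4.** *Let $T$ be reduced. Let $C\subset U(\mathfrak m)$ be a compact connected group fixing $T$, with Lie algebra $\mathfrak c$. Suppose $T$ has a curvature with values in $\mathfrak c$, and let $R$ be its $C$-average. Then the model of $(T,R)$ is a sum of parabolic models $\mathfrak h_j\oplus\mathfrak m_j$, and $\mathfrak c=\bigoplus\mathfrak h_j$. For each $j$, either*

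*(a) $\mathcal K(\mathfrak h_j)=0$, or*

*(b) $T|_{\mathfrak m_j}$ has twistor type, for an $\mathfrak h_j$-invariant splitting $\mathcal H\oplus\mathcal V$, and $\mathfrak z(\mathfrak h_j)\subset\mathbb R(J_{\mathcal H}+2J_{\mathcal V})$.*

*Proof.* The average $R$ is a $C$-invariant curvature for $T$, with $\mathfrak h=\operatorname{im}R\subset\mathfrak c$. So its model exists and Theorem 3 applies.

Each $A\in\mathfrak c$ defines a derivation of the semisimple algebra $\mathfrak g$ preserving $\mathfrak h$. This derivation is $\operatorname{ad}y$ for some $y$ normalizing $\mathfrak h$. The $\mathfrak m$-component of $y$ is fixed by $\mathfrak h$, hence is zero. Therefore $\mathfrak c=\mathfrak h$.

Now consider one summand, drop the index $j$, and suppose that $\mathcal K(\mathfrak h)\ne0$. The values of the tensors in $\mathcal K(\mathfrak h)$ span a nonzero ideal of $\mathfrak h$. Let $\mathcal H\subset\mathfrak m$ be a nontrivial real irreducible submodule for this ideal.

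For $K\in\mathcal K(\mathfrak h)$, pair symmetry gives $K(\mathcal H,\mathcal H^\perp)=0$. The Bianchi identity then shows that $K(\mathcal H,\mathcal H)$ kills $\mathcal H^\perp$, and that $K(\mathcal H^\perp,\mathcal H^\perp)$ kills $\mathcal H$. Thus the ideal has a direct summand $\mathfrak b$ acting irreducibly on $\mathcal H$ and trivially on $\mathcal H^\perp$. Since $\mathfrak h$ is compact, $\mathfrak b$ is an ideal of $\mathfrak h$. Hence $\mathcal H=\mathfrak b\mathfrak m$ is invariant under $\mathfrak h$ and $J$.

We determine the components of $T$ that involve $\mathcal H$.

*One argument in $\mathcal H$.* The space $T(\mathcal H^\perp,\mathcal H^\perp)$ is fixed by $\mathfrak b$, so it lies in $\mathcal H^\perp$. This component vanishes.

*Two arguments in $\mathcal H$.* For $\xi\in\mathcal H^\perp$, the operator $T_\xi|_{\mathcal H}$ commutes with $\mathfrak b$. By Schur's lemma its $J$-linear part is $f(\xi)J$. The linear form $f$ is $\mathfrak h$-invariant, hence zero. So $T_\xi|_{\mathcal H}$ anticommutes with $J$.

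By Schur's lemma again, the $\mathfrak b$-invariant $(2,0)$-forms on $\mathcal H$ span at most a complex line, and the nonzero ones are nondegenerate. By the type of $T$, this component is therefore either zero or $\beta\wedge\bar\alpha+\bar\beta\wedge\alpha$, with $\beta$ nondegenerate and $\alpha$ a $(1,0)$-form on $\mathcal H^\perp$.

*Three arguments in $\mathcal H$.* For $x\in(\mathcal H^\perp)^+$, the operator $T_x$ maps $\mathcal H^+$ into both $\mathfrak m^+$ and $\overline{\mathcal H^+}$. So it kills $\mathcal H^+$. Thus $(\mathcal H^\perp)^+$ is an ideal of the Lie algebra $\mathfrak m^+$.

The algebra $\mathfrak b$ acts by derivations on the quotient, irreducibly over $\mathbb R$. The quotient is therefore abelian or semisimple. It is not semisimple, because a compact group of automorphisms would preserve a compact real form. So it is abelian, which means $T|_{\mathcal H}=0$.

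Since $\mathcal H\not\subset\ker T$, the component with two arguments in $\mathcal H$ is nonzero. Hence $\mathcal V=T(\mathcal H,\mathcal H)$ is a complex line, and $(\mathcal H\oplus\mathcal V)^+$ is a Heisenberg algebra.

It remains to prove that $\mathfrak m=\mathcal H\oplus\mathcal V$. Pair symmetry gives $R(\mathcal H,\mathcal H^\perp)=0$. With the description of $T$ above, this shows that $\mathfrak g=(\mathfrak h\oplus\mathcal H^\perp)\oplus\mathcal H$ is a $\mathbb Z_2$-grading. So $I=\mathcal H+[\mathcal H,\mathcal H]$ is an ideal of $\mathfrak g$. Its projection to $\mathfrak m$ is $\mathcal H\oplus\mathcal V$.

In the notation (1), the $\mathfrak m^+$-component of $(0,0,x)$ is $-(x,x,0)$. If $I$ contained a simple ideal of the summand $\mathfrak k^{\mathbb C}$, the Heisenberg algebra would contain a simple subalgebra. Therefore $I=\mathfrak u$. But $\mathfrak u^{\mathbb C}$ projects onto all of $\mathfrak m^+$: it contains $\mathfrak n$, and $(x,0,0)$ projects to $(x,x,0)$ for $x\in\mathfrak k^{\mathbb C}$. So $\mathfrak m=\mathcal H\oplus\mathcal V$.

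Finally, an element of $\mathfrak z(\mathfrak h)$ acts on $\mathcal H$ as $tJ$, by Schur's lemma. It then acts on $\mathcal V^+=[\mathcal H^+,\mathcal H^+]$ as $2it$. ∎

## 6. Proof of Theorem A

**The bundles (2) are BTP.** Write $\theta=\sum\theta_a\xi_a$ in an orthonormal basis of $E$, and put $F_a=d\theta_a$. Let $D$ be the pullback to $\ker\theta$ of the Bismut connection of $N$. Define a Hermitian connection by
$$\nabla\xi_a=0,\qquad \nabla=D+\sum_a\theta_a\otimes F_a\quad\text{on }\ker\theta.\tag{6}$$
For horizontal lifts $X,Y$, its torsion satisfies
$$T(X,Y)=T^N(X,Y)+\sum_a F_a(X,Y)\xi_a,\qquad T(\xi_a,X)=F_aX,\qquad T(\xi_a,\xi_b)=0.$$
So $T=T^N+\sum\theta_a\wedge F_a$ is a 3-form of type $(2,1)+(1,2)$. Hence $J$ is integrable and $\nabla$ is the Bismut connection. The tensors $T^N$ and $F_b$ are $D$-parallel and are annihilated by every $F_a$. Thus $\nabla T=0$.

**The converse.** Let $M$ be BTP and simply connected, and apply Lemma 1 at a point $o$. The $\xi_a$ extend to parallel vector fields, and $d\theta_a=F_a$. On tensors,
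$$\mathcal L_{\xi_a}=\nabla_{\xi_a}-F_a.$$
So the $\xi_a$ commute and preserve $g$, $J$, $T$ and the $F_b$.

The metric, complex structure and connection therefore descend to the local quotients $N$ by these fields. The descended connection is Hermitian, with torsion $T'$. Both $T'$ and the $F_a$ are parallel for it. In particular $N$ is BTP. Formula (6) holds and defines $D$ globally on $\ker\theta=E^\perp$.

Decompose $W$ into joint eigenspaces of the commuting operators $F_a$. On each eigenspace, every $F_a$ is a real multiple of $J$.

On $\mathfrak m'$, let $C$ be the identity component of the group of unitary maps fixing $T'$ and all $F_a|_{\mathfrak m'}$. The curvature of $N$ restricts to a curvature for $T'$ with values in $\mathfrak c$. Proposition 4 gives $\mathfrak m'=\bigoplus\mathfrak m_j$ and $\mathfrak c=\bigoplus\mathfrak h_j$. By the definition of $C$,
$$F_a|_{\mathfrak m'}\in\mathfrak z(\mathfrak c)=\bigoplus\mathfrak z(\mathfrak h_j).\tag{7}$$

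All these summands of $W$ and $\mathfrak m'$ are invariant under the holonomy of $D$ and under the $F_a$. They give a splitting
$$\ker\theta=\mathcal D_1\oplus\dots\oplus\mathcal D_r$$
that is parallel for $D$ and $\nabla$. The form $T'$ is a sum of 3-forms on the individual summands, so the Levi-Civita connection of $N$ also preserves the splitting. By the local de Rham theorem, $N$ is a Hermitian product $N_1\times\dots\times N_r$.

The factors coming from $W$ are Kähler. In case (b) of Proposition 4, the factor is locally a twistor space by (F1).

In case (a), the curvature of the factor at any point, transported to $o$, is a curvature for $T'|_{\mathfrak m_j}$ with values in $\mathfrak h_j$. Since $\mathcal K(\mathfrak h_j)=0$, it equals the curvature of the parabolic model. It is thus parallel, and by (F5) the factor is locally that parabolic space.

By (7), Proposition 4(b) and the choice of the eigenspaces, $d\theta=\sum_jF^j$ with $F^j\in\mathfrak z(N_j)\otimes E$. This is (2). ∎

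## 7. Proof of Theorem B

Suppose $\lambda$ is regular. Then $P\times_\lambda E$ is BTP by Theorem A. It is simply connected, being the base of a bundle with connected fibres and simply connected total space. The metric $g_{\ker\eta}+|\eta|^2+|de+\lambda\eta|^2$ on $P\times E$ is uniformly equivalent to the complete product metric, and it makes the quotient map a Riemannian submersion. So the quotient is complete.

Conversely, let $M$ be complete, simply connected and BTP. Keep the notation of Section 6. The flows of the $\xi_a$ define an action of $E$ on $M$.

**Step 1: the blocks.** If $N_j$ is locally a parabolic space $X$, as in case (a), put $P_j=\widehat X$. For $A\in\mathfrak z(\mathfrak h_j)$ and $Y,Y'\in\mathfrak m_j$,
$$Q(A,d\eta_j(Y,Y'))=-\langle AY,Y'\rangle.$$
So the components of $d\eta_j$ span $\mathfrak z(X)$, and $F^j=\lambda_jd\eta_j$ for a linear map $\lambda_j:\mathfrak a_j\to E$.

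For the other factors, $F^j=\psi_j\otimes v_j$, where $\psi_j$ spans $\mathfrak z(N_j)$ and $v_j\in E$. The distribution $\mathcal D_j\oplus\mathbb Rv_j$ is parallel and closed under $T$. It is therefore integrable, with complete totally geodesic leaves. Let $P_j$ be the universal cover of the leaf through $o$, and $\iota_j:P_j\to M$ the resulting immersion.

If $v_j=0$, then $P_j$ is a block of type 1, using (F1) in the twistor case.

If $v_j\neq0$, let $\mathfrak a_j=\mathbb R$ act by the flow of $v_j$. Define $\lambda_j(1)=v_j$ and $\iota_j^*\theta=\eta_jv_j$, so that $d\eta_j=\psi_j$. For a Kähler factor take $\psi_j=2\omega$. Then $P_j$ is Sasakian.

For a twistor factor, $\psi_j$ is proportional to the Kähler–Einstein form. Normalize it so that the associated Sasakian structure is Einstein. A Sasakian structure is locally determined by its transverse Kähler structure, so $P_j$ is locally the 3-Sasakian Konishi bundle [BG, Chapter 13]. Since $P_j$ is analytic and simply connected, the other two Reeb fields extend as Killing fields, and the 3-Sasakian identities persist. So $P_j$ is a block of type 3.

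Put $P=\prod P_j$ and $\lambda=\sum\lambda_j$. Each $\ker\eta_j$ carries the pullback of the Bismut connection of its local quotients.

**Step 2: developing paths.** Let $Z$ be the manifold of triples $(p,x,\phi)$, where $p\in P$, $x\in M$, and $\phi=\bigoplus\phi_j$ with $\phi_j:(\ker\eta_j)_{p_j}\to(\mathcal D_j)_x$ unitary. Call a curve in $Z$ horizontal if $\phi$ is parallel along it, using $D$ on $M$, and
$$\dot x=\phi(\dot p_{\ker\eta})+\lambda\eta(\dot p).$$
This defines an Ehresmann connection on $Z\to P$. Every smooth path $[0,1]\to P$ lifts, because $|\dot x|$ is bounded, $M$ is complete, and the unitary groups are compact.

*Lifts of vector fields from different factors of $P$ commute.* To see this, use a local chart $N_1\times\dots\times N_r\times E$ of $M$ in which $\theta=de+\sum\alpha_j$, where $\alpha_j$ is a primitive of $F^j$ on $N_j$. Then locally $Z=Z_1\times\dots\times Z_r\times E$, where $Z_j$ records $p_j$, the $N_j$-coordinate, and $\phi_j$. The lift of a field on $P_j$ has components only along $Z_j$ and $E$, and both depend only on the $Z_j$-coordinate. This proves the assertion.

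Consequently, for a path $\gamma=(\gamma_1,\dots,\gamma_r)$, the connection is flat over the cube $(t_1,\dots,t_r)\mapsto(\gamma_1(t_1),\dots,\gamma_r(t_r))$. So the endpoint of a lift of $\gamma$ is unchanged if we traverse the $\gamma_j$ one at a time, in any order.

**Step 3: a global horizontal section.** Call $(p,x,\phi)$ *$j$-good* if $\phi_j$ is the differential of a local holomorphic isometry, from the local quotient of $P_j$ to $N_j$, that pulls $F^j$ back to $\lambda_jd\eta_j$. Call it *good* if it is $j$-good for all $j$. Step 1 provides a good point $z_0$ over $o$, with $\phi_j=d\iota_j$ whenever $P_j$ covers a leaf.

We claim that every lift starting at $z_0$ ends at a good point. If $P_j=\widehat X$, then by (F5) being $j$-good means that $\phi_j$ matches the torsions, the curvatures and the forms $\lambda_jd\eta_j$, $F^j$. These tensors are parallel, so the condition persists.

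Otherwise, traverse $\gamma_j$ first. Along this part of the lift, $x=\iota_j(p_j)$ and $\phi_j=d\iota_j$, so the lift stays $j$-good. While the other coordinates move, the $Z_j$-coordinate is constant in each chart. So the endpoint is $j$-good, and the claim follows.

A local horizontal section passes through each good point. Indeed, the local isometries define a map $f$ from a neighbourhood in $P$ to $N$. The $E$-valued form $\lambda\eta-f^*\sum\alpha_j$ is closed, so it has a local primitive $e$ with any prescribed initial value. The section is $p\mapsto(p,(f(p),e(p)),df|_{\ker\eta})$.

The germ of a horizontal section is determined by one value. Hence the germ at $z_0$ continues along every path. Since $P$ is simply connected, we obtain a global horizontal section $p\mapsto(p,x(p),\phi(p))$.

**Step 4: the quotient.** Define $\Phi:P\times E\to M$ by $\Phi(p,e)=e\cdot x(p)$. Then $\Phi^*\theta=de+\lambda\eta$, and $d\Phi$ maps $\ker\eta\oplus TE$ unitarily onto $TM$. The kernel of $d\Phi$ is the tangent space to the $\mathfrak a$-orbits.

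By completeness of $P\times E$, paths in $M$ lift to the invariant distribution $\ker\eta\oplus TE$. So $\Phi$ is a fibre bundle, and transport between its fibres is $\mathfrak a$-equivariant. Since $M$ is simply connected, the fibres are connected. They are therefore single orbits, all with the same discrete stabilizer $\Gamma$.

Thus $\Phi$ is a principal $\mathfrak a/\Gamma$-bundle. Hence $\lambda$ is regular and $M=P\times_\lambda E$ as a Hermitian manifold. ∎

## 8. Consequences

**Corollary 5 (de Rham theorem).** *A complete simply connected BTP manifold with no nonzero parallel vector field is a product of a Kähler manifold, twistor spaces and parabolic spaces.*

*Proof.* Here $E=0$. So Section 7 produces only blocks of types 1 and 4, and $M=P/\mathfrak a$. ∎

**Corollary 6 (BAS manifolds).** *The complete simply connected BAS manifolds are exactly the simply connected principal $E/\Gamma$-bundles with structure (2), where $\Gamma\subset E$ is discrete, over products of simply connected Hermitian symmetric spaces (possibly flat) and parabolic spaces.*

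*Proof.* By (6), $R=R^N+\sum F_a\otimes F_a$. Each $F_a$ commutes with the values of the symmetric map $R^N$, so it annihilates $R^N$. Thus $M$ is BAS if and only if its local quotients $N$ are.

If they are, repeat Section 6 with $C$ required also to fix $R^N|_{\mathfrak m'}$. This group still contains the holonomy, and the $F_a$ still lie in $\mathfrak z(\mathfrak c)$. Averaging now leaves the curvature unchanged. So by (F5) all non-Kähler factors are parabolic, and the Kähler factors are locally symmetric.

Let $N$ now denote the corresponding complete simply connected product. By (F5) and simple connectivity, a local projection continues to a Riemannian submersion $M\to N$. The argument of Section 7, Step 4, shows that it is a principal $E/\Gamma$-bundle. ∎

**Corollary 7 (balanced manifolds).** *The structure (2) is balanced if and only if $d\theta$ is primitive. In particular, the non-Kähler balanced BTP fourfolds are locally exactly:*

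1. *$Sp(2)/T^2$ with a normal metric;*
2. *products of a Riemann surface with $SL(2,\mathbb C)$ or with a three-dimensional twistor space;*
3. *bundles (2) with $E=\mathbb C$ and nonzero primitive curvature, over $SU(3)/T^2$ with a normal metric or over a three-dimensional product of Kähler manifolds.*

*Proof.* The metric is balanced exactly when the contraction $\Lambda T$ with the fundamental form vanishes. On a non-Kähler basic factor this contraction is fixed by $\mathfrak h$ or by $J_{\mathcal H}+2J_{\mathcal V}$, so it is zero. Hence $\Lambda T=\sum(\Lambda F_a)\theta_a$, which proves the first statement.

A parabolic space has complex dimension $\dim_{\mathbb C}\mathfrak n+\dim\mathfrak k$. Those of dimension at most four are $SL(2,\mathbb C)$, $SU(3)/T^2$, $Sp(2)/Sp(1)U(1)$ and $Sp(2)/T^2$. The middle two are twistor spaces.

We may assume that the values of $d\theta$ span $E$ over $\mathbb C$, by moving the orthogonal complement into the base as a flat factor. If $E=0$, we obtain cases 1 and 2.

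Let $E\ne0$. A base of dimension at most two has at most a line of primitive forms in $\bigoplus\mathfrak z(N_j)$, so it would give total dimension at most three. Hence $E=\mathbb C$ and the base is a threefold. Among the non-Kähler basic threefolds, only the parabolic space $SU(3)/T^2$ has a nonzero primitive form in $\mathfrak z(N)$. ∎

**Corollary 8 (Kähler type).** *Let $(M,g,J)$ be compact and BTP, and suppose $(M,J)$ admits some Kähler metric. Then the universal cover of $(M,g,J)$ is a product of a Kähler manifold, flag manifolds with normal metrics, and compact twistor spaces.*

*Proof.* We average the Kähler form; parallel forms are used in a similar way in [CZ]. Both $d$ and the Hodge star preserve the finite-dimensional space of $\nabla$-parallel forms. So the $L^2$-projection $\Pi$ onto this space commutes with $d$. It also commutes with $J$.

If $\kappa$ is a Kähler form, then $\Pi\kappa$ is a closed parallel $(1,1)$-form. Its eigenbundles have parallel fundamental forms $\omega_i$, and $(\Pi\kappa,\omega_i)_{L^2}=(\kappa,\omega_i)_{L^2}>0$. So $\Pi\kappa$ is positive definite.

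For a parallel 2-form $A$, we have $dA=A\cdot T$. Hence $A=\Pi\kappa$ is an invertible element of $\mathfrak{st}(T)$. This forces $E=0$, so the universal cover splits as in Corollary 5. Moreover, $-iA$ is a derivation of $\mathfrak m^+$ with positive eigenvalues, so $\mathfrak m^+$ is nilpotent. Thus $\mathfrak k=0$ in every parabolic factor. ∎

**Remark.** Proofs of the LeBrun–Salamon conjecture have appeared in the preprints [O, HLW]. Granting them, every compact twistor space (T) lies over a Wolf space, so it is a flag manifold with a normal metric. Twistor factors can then be omitted from blocks of type 1 and from Corollaries 5 and 8. None of the proofs above uses these preprints.
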